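# Rootwise bounds for spherical functions on all Riemannian symmetric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Stationary phase predicts that a spherical function is bounded by a sum, over the Weyl group, of products of rank-one factors, one for each positive root. We prove this bound for all symmetric spaces of compact and noncompact type, with no restriction on the spatial variable or the spectral parameter. The compact case is a conjecture of Y. Zhang. In higher rank, the noncompact case was known for complex groups and, on bounded sets, for SL(3,ℝ). The results hold for arbitrary positive root multiplicities. They rest on a two-sided estimate for the Dunkl kernel of an arbitrary finite reflection group.

## 1. Introduction

Let $\Sigma$ be the restricted root system of a symmetric space, with multiplicities $m_\alpha$, Weyl group $W$ and Cartan subspace $\mathfrak a$. We identify $\mathfrak a$ with its dual and write $\alpha(x)=\langle\alpha,x\rangle$, extended bilinearly. Spherical functions are normalized to equal 1 at the origin. The constants below depend only on the root system and the multiplicities.

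**Theorem A (compact type).** *Let $\psi_\mu$ be the spherical function of highest weight $\mu$ on a symmetric space of compact type. For all $\mu$ and all $x\in\mathfrak a$,*
$$|\psi_\mu(\exp ix)|\le C\sum_{w\in W}\prod_{\alpha\in\Sigma^+}\bigl(1+|\sin\alpha(x)|\,|\alpha(w\mu)|\bigr)^{-m_\alpha/2}.$$

This is Conjecture 1.2 of Zhang [Z].

For the noncompact case, let $\Sigma_0^+$ be the set of indivisible positive roots. Put $\kappa_\alpha=(m_\alpha+m_{2\alpha})/2$, $\rho=\frac12\sum_{\alpha\in\Sigma^+}m_\alpha\alpha$, and
$$q_\kappa(a,b)=\Bigl(1+\frac a{1+ab}\Bigr)\Bigl(1+\frac{ab}{1+a}\Bigr)^{-\kappa}=\frac{1+a}{1+ab}\Bigl(1+\frac{ab}{1+a}\Bigr)^{1-\kappa}.\tag{1}$$

**Theorem B (noncompact type).** *Let $\varphi_\lambda$ be the spherical function of a connected noncompact semisimple Lie group with finite centre. For all $\lambda\in\mathfrak a_{\mathbb C}$ and all $x$ in the closed positive chamber,*
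$$|\varphi_\lambda(\exp x)|\le C\,e^{-\rho(x)}\max_{w\in W}e^{-\langle w\operatorname{Im}\lambda,x\rangle}\sum_{w\in W}\prod_{\alpha\in\Sigma_0^+}q_{\kappa_\alpha}\bigl(\alpha(x),|\alpha(w\lambda)|\bigr).$$

In particular, for real $\lambda$ and $|x|\le T$,
$$|\varphi_\lambda(\exp x)|\le C_T\sum_{w\in W}\prod_{\alpha\in\Sigma^+}\bigl(1+|\alpha(x)\alpha(w\lambda)|\bigr)^{-m_\alpha/2}.\tag{2}$$

**Theorem C (Dunkl kernel).** *Let $E_k$ be the Dunkl kernel of a root system $R$, not necessarily crystallographic, with multiplicity $k>0$. For all $x,\lambda\in\mathfrak a$,*
$$\sum_{w\in W}|E_k(x,iw\lambda)|\asymp\sum_{w\in W}\prod_{\alpha\in R^+}\bigl(1+|\alpha(x)\alpha(w\lambda)|\bigr)^{-k_\alpha}.$$

Spherical functions of Cartan motion groups are $W$-averages of Dunkl kernels with $k_\alpha=m_\alpha/2$. They therefore satisfy (2) for all $x$, with one constant. Theorem C shows that the majorant is the true size of the nonsymmetric kernel. The symmetric functions have zeros, and we claim no pointwise lower bound for them.

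### Previous results

The difficulty is that $x$ and $\lambda$ may approach root hyperplanes simultaneously and at many different scales. Rank one is classical.

*Noncompact type.* Duistermaat, Kolk and Varadarajan [DKV] proved (2) for $x$ in a compact equisingular set. Marshall [Ma] proved it when the direction of $\lambda$ stays in a compact regular set; see also Lutsko [Lu]. Blomer–Pohl [BP] and Matz–Templier [MT] obtained uniform bounds with weaker decay. Li [Li] proved (2) for SL(3,ℝ) and stated the expectation that it holds in general.

Brumley, Marshall, Matz and Peterson [BMMP, Theorem 2.5] proved Theorem B for complex groups and real $\lambda$. Li and Zhang [LZ] extended this to complex $\lambda$ and to derivatives. For general groups and small $\operatorname{Im}\lambda$, [BMMP, Theorem 2.4] gives a bound that contains only the factor $1+a/(1+ab)$ of (1) and loses a power of $1+|\lambda|$. Theorem B removes this loss and supplies the full decay in $\lambda$.

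*Compact type.* For regular spectral directions, Theorem A was proved by Clerc [Cl] on compact sets of regular points and by Marshall [Ma] near the origin. Zhang [Z] proved it for the group SU(3), and Li and Zhang [LZ] for all compact semisimple groups. These last results, like those for complex groups, concern $m_\alpha\equiv2$, where there is an explicit formula.

*Dunkl kernel.* Rösler and de Jeu [RJ] found the asymptotics inside the chambers. Langen [La] proved upper bounds that are uniform in $x$ for a regular spectral parameter. See also [CLWW] for weighted estimates across the spectral walls.

### Method

Kuznetsova and Song [KS] estimate $\varphi_\lambda$ by induction over Levi subgroups, after multiplying it by the square root of the Plancherel density. This density is $W$-invariant, so the coefficients of Harish-Chandra's constant term cancel. The remainder term costs them a power of $|\lambda|$.

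We run the same normalized induction near an arbitrary point $x_0$. There the eigenfunction solves the Dunkl system of the roots that are singular at $x_0$, up to smooth terms of order zero. (An algebraic counterpart is the completion isomorphism of [BE].) We expand it in the Dunkl kernels of this subsystem. The Plancherel theorem bounds the coefficients with no loss, and there is no remainder term. This proves Theorem C, Theorem A and (2). Finally, the local estimate gives a remainder bound at infinity with no loss in $\lambda$, and the induction of [KS] then yields Theorem B.

## 2. Notation and quoted results

Let $R$ be a root system in a Euclidean space $\mathfrak a$. It need not be reduced or span $\mathfrak a$, and it may be empty. Fix a positive system $R^+$ with open chamber $\mathfrak a^+$, and a $W$-invariant function $k:R\to(0,\infty)$. Set $k_\beta=0$ for $\beta\notin R$, and $(wf)(x)=f(w^{-1}x)$. A prime marks objects attached to a subsystem $R'$. Put
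$$\omega(x)=\prod_{\alpha\in R^+}|\alpha(x)|^{2k_\alpha},\qquad \Omega(\lambda)=\prod_{\alpha\in R^+}(1+|\alpha(\lambda)|)^{2k_\alpha},$$
$$\mathcal M(x,\lambda)=\sum_{w\in W}\prod_{\alpha\in R^+}(1+|\alpha(x)\alpha(w\lambda)|)^{-k_\alpha}.$$
These functions are $W$-invariant in each variable. With $\gamma=2\sum_{R^+}k_\alpha$,
$$\Omega(\lambda)\lesssim(1+|\lambda-\mu|)^\gamma\,\Omega(\mu).\tag{3}$$
On $\mathbb C^W$, let $\sigma_\alpha$ be the symmetric permutation matrix $(\sigma_\alpha v)_w=v_{s_\alpha w}$.

### Dunkl theory

We use the following facts from [dJ]. Proportional roots can be merged by adding their multiplicities, so nonreduced systems need no separate treatment. The Dunkl operators are
$$D_\xi=\partial_\xi+\sum_{\alpha\in R^+}k_\alpha\alpha(\xi)\frac{1}{\alpha}(1-s_\alpha).$$
The kernel $e_\lambda(x)=E_k(x,i\lambda)$ is entire in both variables. It satisfies $D_\xi e_\lambda=i\langle\lambda,\xi\rangle e_\lambda$ and $e_\lambda(0)=1$, and
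$$e_\lambda(x)=e_x(\lambda)=e_{w\lambda}(wx),\qquad e_\lambda(tx)=e_{t\lambda}(x).$$
For real $x$ we have $|e_\lambda(x)|\le|W|^{1/2}e^{|x||\operatorname{Im}\lambda|}$, and $\overline{e_\lambda(x)}=e_{-\lambda}(x)$ if $\lambda$ is also real. If $z\perp R$, then $e_\lambda(x+z)=e^{i\langle\lambda,z\rangle}e_\lambda(x)$.

For $f\in C_c^\infty(\mathfrak a)$, the transform $\hat f(\lambda)=\int f\,e_{-\lambda}\,\omega\,dx$ is rapidly decreasing, and $\widehat{D_\xi f}(\lambda)=i\langle\lambda,\xi\rangle\hat f(\lambda)$. For a constant $c_k>0$,
$$f(x)=c_k\int\hat f(\lambda)e_\lambda(x)\,\omega(\lambda)\,d\lambda,\qquad\int|f|^2\omega=c_k\int|\hat f|^2\omega.\tag{4}$$
We write $\mathcal E(x,\lambda)=\bigl(\sum_w|e_{w\lambda}(x)|^2\bigr)^{1/2}$. Theorem C says that $\mathcal E\asymp\mathcal M$.

### Heckman–Opdam theory

Now let $R$ be crystallographic. The references are [HS, Part I] and [O]. Put $\rho=\frac12\sum_{R^+}k_\alpha\alpha$ and $\delta=\prod_{R^+}|2\sinh(\alpha/2)|^{2k_\alpha}$. Let $R_0^+$ be the set of indivisible positive roots, and put $\kappa_\alpha=k_\alpha+k_{2\alpha}$. The Cherednik operators
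$$T_\xi=\partial_\xi+\sum_{\alpha\in R^+}\frac{k_\alpha\alpha(\xi)}{1-e^{-\alpha}}(1-s_\alpha)-\rho(\xi)$$
commute with each other.

**(H1)** [O, Theorem 3.15, Proposition 6.1] There is a unique analytic function $G_\zeta$ on $\mathfrak a$ with $T_\xi G_\zeta=\langle\zeta,\xi\rangle G_\zeta$ and $G_\zeta(0)=1$. It is entire in $\zeta$, and
$$|G_\zeta(x)|\le|W|^{1/2}\max_we^{\operatorname{Re}\langle w\zeta,x\rangle}.$$
The hypergeometric function is $F_\zeta=|W|^{-1}\sum_wwG_\zeta$. It satisfies $F_{-\zeta}(-x)=F_\zeta(x)$, and $p(T)F_\zeta=p(\zeta)F_\zeta$ for $W$-invariant polynomials $p$. If $z\perp R$, then $F_\zeta(x+z)=e^{\langle\zeta,z\rangle}F_\zeta(x)$.

**(H2)** The $\mathbf c$-function is
$$\mathbf c(\zeta)=\text{const}\prod_{\alpha\in R^+}\frac{\Gamma(\langle\zeta,\alpha^\vee\rangle+\frac12k_{\alpha/2})}{\Gamma(\langle\zeta,\alpha^\vee\rangle+\frac12k_{\alpha/2}+k_\alpha)}.$$
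For real $\lambda$, Stirling's formula gives
$$|\mathbf c(i\lambda)|\asymp\prod_{\alpha\in R_0^+}\frac{(1+|\alpha(\lambda)|)^{1-\kappa_\alpha}}{|\alpha(\lambda)|}.\tag{5}$$
For regular $\zeta\in i\mathfrak a$ and $x\in\mathfrak a^+$ there is an absolutely convergent expansion
$$e^{\rho(x)}F_\zeta(x)=\sum_{w\in W}\mathbf c(w\zeta)e^{\langle w\zeta,x\rangle}\sum_{\nu\in\mathbb Z_{\ge0}R^+}\Gamma_\nu(w\zeta)e^{-\nu(x)}.\tag{6}$$
Here $\Gamma_0=1$, $\Gamma_\nu=0$ for $\nu\notin\mathbb Z_{\ge0}R^+$, and
$$\langle\nu,\nu-2\zeta\rangle\Gamma_\nu(\zeta)=2\sum_{\alpha\in R^+}k_\alpha\sum_{l\ge1}\langle\nu-l\alpha+\rho-\zeta,\alpha\rangle\Gamma_{\nu-l\alpha}(\zeta).$$

**(H3)** [O, Theorems 8.6 and 9.13] For $f\in C_c^\infty(\mathfrak a)$, the function $\tilde f(\lambda)=\int f\,G_{-i\lambda}\,\delta\,dx$ is rapidly decreasing on $\mathfrak a$, and
$$\int|f|^2\delta=\text{const}\sum_{w\in W}\int_{\mathfrak a}|\widetilde{wf}(\lambda)|^2\,|\mathbf c(i\lambda)|^{-2}d\lambda.$$

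**(H4)** [HS, Part I, Chapter 3], [O, §2] Suppose that $R$ spans $\mathfrak a$. Let $P$ be the weight lattice and $Q^\vee$ the coroot lattice. For $\xi\in\mathfrak a$, the operator $T_\xi$ preserves $\mathbb C[P]=\operatorname{span}\{e^\nu:\nu\in P\}$. It is symmetric for the inner product with norm
$$\|f\|^2=\int_{\mathfrak a/2\pi Q^\vee}|f(ix)|^2\prod_{\alpha\in R^+}|\sin(\alpha(x)/2)|^{2k_\alpha}dx.$$
For dominant $\mu\in P$, the function $F_{\mu+\rho}$ lies in $\mathbb C[P]$; it is the normalized Jacobi polynomial. With $z_\alpha=\langle\mu+\rho,\alpha^\vee\rangle$, the norm and evaluation formulas and Stirling's formula give
$$\|F_{\mu+\rho}\|^2=\text{const}\prod_{\alpha\in R^+}\frac{\Gamma(z_\alpha+\frac12k_{\alpha/2})\,\Gamma(z_\alpha-\frac12k_{\alpha/2}-k_\alpha+1)}{\Gamma(z_\alpha+\frac12k_{\alpha/2}+k_\alpha)\,\Gamma(z_\alpha-\frac12k_{\alpha/2}+1)}\asymp\Omega(\mu+\rho)^{-1}.\tag{7}$$

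For a symmetric space, take $R=2\Sigma$ and $k_{2\alpha}=m_\alpha/2$. Then $\varphi_\lambda(\exp x)=F_{i\lambda}(x)$ and $\psi_\mu(\exp ix)=F_{\mu+\rho}(ix)$. Rescaling roots changes our majorants by bounded factors. So Theorems A and B are special cases of Theorems A′ and B′ below, which allow all $k>0$.

We shall use the eigenvalue equations as a first-order system. For a simple root $\alpha$, direct computation gives
$$s_\alpha T_\xi-T_{s_\alpha\xi}s_\alpha=-(k_\alpha+2k_{2\alpha})\alpha(\xi).$$
By induction on the length $\ell(w)$,
$$T_\xi w=wT_{w^{-1}\xi}+\sum_{\ell(v)<\ell(w)}n_{wv}(\xi)\,v,$$
where the $n_{wv}$ are linear forms depending only on $R^+$ and $k$. Hence, if $T_\xi g=\langle\zeta,\xi\rangle g$ for all $\xi$, the functions $g_w=wg$ satisfy
$$\partial_\xi g_w+\sum_{\alpha\in R^+}\frac{k_\alpha\alpha(\xi)}{1-e^{-\alpha}}(g_w-g_{s_\alpha w})=\langle w\zeta+\rho,\xi\rangle g_w+\sum_{\ell(v)<\ell(w)}n_{wv}(\xi)g_v.\tag{8}$$

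## 3. Three lemmas

The first lemma is a version of the Plancherel–Pólya argument.

**Lemma 1.** *Let $t>0$, and let $g$ be entire on $\mathfrak a_{\mathbb C}$ with $|g(\lambda)|\le C_ge^{t|\operatorname{Im}\lambda|}$. Let $p:\mathfrak a\to(0,\infty)$ satisfy*
$$p(\lambda)\le A(1+t|\lambda-\mu|)^Ap(\mu),$$
*and suppose that $S=\sup_{\mathfrak a}p|g|$ is finite. Then there is a ball of radius $c/t$ in $\mathfrak a$ on which $p|g|\ge cS$ and $|\alpha(\lambda)|\ge c/t$ for all $\alpha\in R$. The constant $c>0$ depends only on $A$, $R$ and $\dim\mathfrak a$.*

*Proof.* By scaling, assume $t=1$. By the Paley–Wiener–Schwartz theorem, the Euclidean Fourier transform of $g|_{\mathfrak a}$ is supported in the closed unit ball. Thus $g=g*\phi$ for a fixed Schwartz function $\phi$, and the hypothesis on $p$ gives $p|\nabla g|\lesssim S$.

Choose $\lambda_0$ with $p(\lambda_0)|g(\lambda_0)|\ge S/2$. Since $p\asymp p(\lambda_0)$ on $B(\lambda_0,1)$, we have $p|g|\gtrsim S$ on a ball $B(\lambda_0,c_1)$ of fixed radius. By comparing volumes, $B(\lambda_0,c_1/2)$ contains a point at distance at least $c_2>0$ from every root hyperplane. Take a small ball about this point. ∎

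**Lemma 2.** *For $T>0$ and $\lambda\in\mathfrak a$,*
$$\int_{|x|<T}|e_\lambda|^2\,\omega\,dx\lesssim_T\Omega(\lambda)^{-1}.$$
*If $R$ is crystallographic, the same bound holds for $G_{i\lambda}$.*

*Proof.* Let $f\in C_c^\infty(\{|x|<T\})$. Apply Lemma 1 with $g=\hat f$, $t=T$ and $p=\Omega^{1/2}$. The supremum $S$ is finite because $\hat f$ decreases rapidly. On the resulting ball $\omega\asymp\Omega$, so (4) gives
$$\sup_{\lambda\in\mathfrak a}\Omega(\lambda)|\hat f(\lambda)|^2=S^2\lesssim\int|\hat f|^2\omega\lesssim\int|f|^2\omega.$$
The claim follows by duality.

For $G_{i\lambda}$, use $\tilde f$ and the term $w=1$ in (H3). On the ball from Lemma 1 we have $|\mathbf c(i\lambda)|^{-2}\asymp\Omega(\lambda)$ by (5), and $\delta\asymp\omega$ for $|x|<T$. ∎

**Lemma 3.** *For $L$ large enough and all $x,\lambda\in\mathfrak a$,*
$$\int_{\mathfrak a}(1+|\mu-\lambda|)^{-L}\,\Omega(\mu)^{-1/2}\,|e_\mu(x)|\,\omega(\mu)\,d\mu\lesssim\Omega(\lambda)^{1/2}\mathcal E(x,\lambda).$$

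*Proof.* Fix $x$ and put $\Phi(\lambda)=(e_{wx}(\lambda))_{w\in W}$, so that $|\Phi(\lambda)|=\mathcal E(x,\lambda)$. As in [RJ], the eigenvalue equations form a first-order system on $\mathfrak a^+$:
$$\partial_\xi\Phi=i\operatorname{diag}(\langle wx,\xi\rangle)\Phi-\sum_{\alpha\in R^+}k_\alpha\frac{\alpha(\xi)}{\alpha(\lambda)}(1-\sigma_\alpha)\Phi.$$
The first matrix is skew-Hermitian, and $0\le1-\sigma_\alpha\le2$. For $\xi\in\overline{\mathfrak a^+}$ it follows that
$$-2(\partial_\xi\log\omega)|\Phi|^2\le\partial_\xi|\Phi|^2\le0.$$
Thus $|\Phi|$ is nonincreasing and $\omega|\Phi|$ is nondecreasing in every dominant direction. By continuity this holds on the closed chamber.

Fix $\xi_1$ with $\alpha(\xi_1)\ge|\alpha|$ for all $\alpha\in R^+$. For dominant $\lambda,\mu$, put $\nu=\lambda+|\lambda-\mu|\xi_1$. Both $\nu-\lambda$ and $\nu-\mu$ are dominant, so
$$\omega(\mu)\mathcal E(x,\mu)\le\omega(\nu)\mathcal E(x,\nu)\le\omega(\nu)\mathcal E(x,\lambda)\lesssim(1+|\lambda-\mu|)^\gamma\,\Omega(\lambda)\,\mathcal E(x,\lambda).$$
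Passing to dominant representatives does not increase $|\lambda-\mu|$. Hence the inequality between the outer terms holds for all $\lambda,\mu$. Combine it with $|e_\mu(x)|\le\mathcal E(x,\mu)$ and (3), and integrate. ∎

## 4. A comparison principle

The next proposition replaces the constant term expansion at finite points.

**Proposition 4.** *Let $B$ be an open ball centred at $0$. Fix smooth functions $V_{jl}(\xi,\cdot)$ on $B$, for $1\le j,l\le n$, depending linearly on $\xi\in\mathfrak a$. Suppose that $u_1,\dots,u_n\in C^\infty(B)$ are permuted by $W$ and satisfy*
$$D_\xi u_j=i\langle\lambda_j,\xi\rangle u_j+\sum_lV_{jl}(\xi,\cdot)\,u_l\qquad(\xi\in\mathfrak a)\tag{9}$$
*for some $\lambda_1,\dots,\lambda_n\in\mathfrak a$. Put $\|u\|_B^2=\sum_j\int_B|u_j|^2\omega$ and $d(\mu)=\min_j|\mu-\lambda_j|$.*

*(a) For every $\chi\in C_c^\infty(B)$, every integer $L\ge0$ and all $\mu\in\mathfrak a$,*
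$$|\widehat{\chi u_j}(\mu)|\le C_{\chi,L}\,(1+d(\mu))^{-L}\,\Omega(\mu)^{-1/2}\,\|u\|_B.$$

*(b) For $y\in\frac12B$,*
$$|u_j(y)|\le C\,\|u\|_B\sum_l\Omega(\lambda_l)^{1/2}\,\mathcal E(y,\lambda_l).$$

*The constants may depend on $R,k,B,n,V$. They do not depend on the $u_j$ or the $\lambda_j$.*

*Proof.* We prove (a) by induction on $L$, for all $\chi$ at once. For $L=0$ it follows from the Cauchy–Schwarz inequality and Lemma 2.

For the inductive step, use the Leibniz rule
$$D_\xi(\chi u_j)=\chi D_\xi u_j+(\partial_\xi\chi)u_j+\sum_{\alpha\in R^+}k_\alpha\alpha(\xi)\,\frac{\chi-s_\alpha\chi}{\alpha}\,s_\alpha u_j.$$
Each $(\chi-s_\alpha\chi)/\alpha$ belongs to $C_c^\infty(B)$, and each $s_\alpha u_j$ is one of the $u_l$. Insert (9) and take Dunkl transforms. This expresses
$$i\langle\mu-\lambda_j,\xi\rangle\,\widehat{\chi u_j}(\mu)$$
as a sum of at most $n+1+|R^+|$ terms $\widehat{\chi_1u_l}(\mu)$. The functions $\chi_1\in C_c^\infty(B)$ come from a finite list determined by $\chi,\xi,V,R,k$.

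Let $\xi$ run through an orthonormal basis and apply the inductive hypothesis to each $\chi_1$. This bounds $|\mu-\lambda_j|\,|\widehat{\chi u_j}(\mu)|$ by the right side of (a) with exponent $L$. Since $|\mu-\lambda_j|\ge d(\mu)$, adding the inductive hypothesis for $\chi$ gives (a) with exponent $L+1$.

For (b), take $\chi=1$ on $\frac12B$ and apply the inversion formula (4) to $\chi u_j$. Then use (a), the inequality $(1+d(\mu))^{-L}\le\sum_l(1+|\mu-\lambda_l|)^{-L}$, and Lemma 3. ∎

## 5. Proof of Theorem C

We prove $\mathcal E\asymp\mathcal M$ by induction on the number of roots. If $R$ is empty, both sides equal 1.

Both sides depend on $x$ only through its projection to $\operatorname{span}R$, and they are constant when this projection is zero. Both are invariant under $(x,\lambda)\mapsto(tx,\lambda/t)$ for $t>0$. By compactness, it therefore suffices to fix a unit vector $x_0\in\operatorname{span}R$ and prove the estimate for $x$ near $x_0$, uniformly in $\lambda$.

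Let $R'=\{\alpha\in R:\alpha(x_0)=0\}$. This is a proper subsystem, and $W'$ fixes $x_0$. Choose a ball $B$ about $0$ such that no root outside $R'$ vanishes on $x_0+\overline B$. Then $\omega(x_0+y)=\theta(y)\omega'(y)$, with $\theta$ smooth and positive on $\overline B$.

Put $u_w^\lambda(y)=e_{w\lambda}(x_0+y)$ for $w\in W$. These functions are permuted by $W'$, and
$$D'_\xi u^\lambda_w=i\langle w\lambda,\xi\rangle u^\lambda_w-\sum_{\alpha\in R^+\setminus R'}\frac{k_\alpha\alpha(\xi)}{\alpha(x_0+y)}\bigl(u^\lambda_w-u^\lambda_{s_\alpha w}\bigr).$$
This is a system (9) for $R'$, with $V$ independent of $\lambda$. Lemma 2 for $R$ gives
$$\|u^\lambda\|_{L^2(B,\omega')}\lesssim\Omega(\lambda)^{-1/2}.\tag{10}$$
We claim that, for $y\in\frac12B$,
$$\Omega(\lambda)^{1/2}\,\mathcal E(x_0+y,\lambda)\asymp\sum_{w\in W}\Omega'(w\lambda)^{1/2}\,\mathcal E'(y,w\lambda).\tag{11}$$

The upper bound is Proposition 4(b) for $R'$, together with (10).

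For the lower bound, fix $\mu\in\mathfrak a$ and a real $\chi\in C_c^\infty(B)$ equal to 1 on $\frac12B$. Define $f(x_0+y)=\chi(y)e'_\mu(y)$. Its transform for $R$ is
$$\hat f(\nu)=\int\chi\,\theta\,\overline{u_1^\nu}\,e'_\mu\,\omega'\,dy.$$
This is the complex conjugate of the $R'$-transform of $\chi\theta u_1^\nu$ at $\mu$. Proposition 4(a) and (10) therefore give
$$|\hat f(\nu)|\lesssim\Omega'(\mu)^{-1/2}\,\Omega(\nu)^{-1/2}\sum_{w\in W}(1+|\nu-w\mu|)^{-L}.$$
Apply the inversion formula and Lemma 3 for $R$. Since $\Omega$ and $\mathcal E$ are $W$-invariant,
$$\Omega'(\mu)^{1/2}\,|e'_\mu(y)|\lesssim\Omega(\mu)^{1/2}\,\mathcal E(x_0+y,\mu)\qquad(y\in\tfrac12B).$$
Summing over $\mu\in W\lambda$ completes the proof of (11).

Now put $x=x_0+y$. We have $\alpha(x)=\alpha(y)$ for $\alpha\in R'$, and $|\alpha(x)|\asymp1$ for the other roots. By (11), the inductive hypothesis and the $W'$-invariance of $\Omega'$,
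$$\mathcal E(x,\lambda)\asymp\sum_{w\in W}\Bigl(\frac{\Omega'(w\lambda)}{\Omega(w\lambda)}\Bigr)^{1/2}\prod_{\alpha\in R'^+}(1+|\alpha(x)\alpha(w\lambda)|)^{-k_\alpha}.$$
The first factor equals $\prod_{\alpha\in R^+\setminus R'}(1+|\alpha(w\lambda)|)^{-k_\alpha}$. So the right side is comparable to $\mathcal M(x,\lambda)$. ∎

## 6. The compact case

**Theorem A′.** *Let $R$ be crystallographic and span $\mathfrak a$. For all dominant $\mu\in P$ and all $x\in\mathfrak a$,*
$$|F_{\mu+\rho}(ix)|\lesssim\sum_{w\in W}\prod_{\alpha\in R^+}\bigl(1+|\sin(\alpha(x)/2)|\,|\alpha(w\mu)|\bigr)^{-k_\alpha}.$$

*Proof.* Consider the space of all $p(T)F_{\mu+\rho}$, with $p$ a polynomial. It is finite-dimensional, because the polynomial ring is a finite module over the invariants. By (H4), the $T_\xi$ act on it as commuting symmetric operators. By (H1), their joint eigenvalues lie in $W(\mu+\rho)$.

Thus $F_{\mu+\rho}$ is an orthogonal sum of at most $|W|$ joint eigenfunctions $g\in\mathbb C[P]$. It suffices to bound each of them. If $g$ has eigenvalue $\zeta\in W(\mu+\rho)$, then (7) gives
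$$\|g\|\le\|F_{\mu+\rho}\|\lesssim\Omega(\zeta)^{-1/2}.$$

The torus $\mathfrak a/2\pi Q^\vee$ is compact, so we may work near a fixed $x_0\in\mathfrak a$. Put
$$R'=\{\alpha\in R:\alpha(x_0)\in2\pi\mathbb Z\}.$$
This is a root subsystem, possibly equal to $R$. For $\alpha\in R'$ we have $s_\alpha x_0\in x_0+2\pi Q^\vee$. Hence the functions $u_w(y)=(wg)(i(x_0+y))$ satisfy $s_\alpha u_w=u_{s_\alpha w}$ for $\alpha\in R'$.

Equation (8) extends meromorphically to $\mathfrak a_{\mathbb C}$. It gives
$$\partial_\xi u_w+\sum_{\alpha\in R^+}\frac{i\,k_\alpha\alpha(\xi)}{1-e^{-i\alpha(x_0+y)}}(u_w-u_{s_\alpha w})=i\langle w\zeta+\rho,\xi\rangle u_w+i\sum_{\ell(v)<\ell(w)}n_{wv}(\xi)u_v.$$
Let $B$ be a small ball about $0$. On $B$, the function $i/(1-e^{-i\alpha(x_0+y)})$ is smooth if $\alpha\notin R'$. If $\alpha\in R'$, it differs from $1/\alpha(y)$ by a smooth function. So $(u_w)$ satisfies a system (9) for $R'$, with $\lambda_w=w\zeta$ and with $V$ independent of $g$ and $\zeta$.

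For $x=x_0+y$ with $y\in B$, the quantity $|\sin(\alpha(x)/2)|$ is comparable to $|\alpha(y)|$ if $\alpha\in R'$, and to 1 otherwise. In particular $\|u\|_{L^2(B,\omega')}\lesssim\|g\|$. Proposition 4(b) and Theorem C, both for $R'$, now give for $y\in\frac12B$
$$\begin{aligned}|g(ix)|&\lesssim\sum_{w\in W}\Bigl(\frac{\Omega'(w\zeta)}{\Omega(w\zeta)}\Bigr)^{1/2}\mathcal M'(y,w\zeta)\\&\asymp\sum_{w\in W}\prod_{\alpha\in R^+}\bigl(1+|\sin(\alpha(x)/2)|\,|\alpha(w\zeta)|\bigr)^{-k_\alpha}.\end{aligned}$$
The last sum is unchanged when $\zeta$ is replaced by $\mu+\rho$. Since the sines are bounded, replacing $\mu+\rho$ by $\mu$ changes it by a bounded factor. ∎

## 7. The noncompact case

For crystallographic $R$, put
$$\mathcal N(x,\lambda)=\sum_{w\in W}\prod_{\alpha\in R_0^+}q_{\kappa_\alpha}\bigl(|\alpha(x)|,|\alpha(w\lambda)|\bigr).$$

**Theorem B′.** *For all $x\in\overline{\mathfrak a^+}$ and $\lambda\in\mathfrak a_{\mathbb C}$,*
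$$e^{\rho(x)}|F_{i\lambda}(x)|\lesssim\mathcal N(x,\lambda)\,\max_{w\in W}e^{-\langle w\operatorname{Im}\lambda,x\rangle}.$$

We use two consequences of the second expression in (1):
$$q_\kappa(a,b)\asymp\frac{(1+b)^{1-\kappa}}{b+1/a}\qquad(a\ge1),\tag{12}$$
$$q_\kappa(a,b)\le(1+a|b-b_1|)^{\kappa+2}\,q_\kappa(a,b_1).\tag{13}$$

In Steps 1–4, $\lambda$ is real and we use induction on the number of roots. The empty system is trivial. By (H1) we may assume that $R$ spans $\mathfrak a$. By continuity we may assume $x\in\mathfrak a^+$.

### Step 1: bounded $x$

The function $(1-e^{-\alpha})^{-1}-\alpha^{-1}$ is smooth on $\mathfrak a$. So (8) shows that the functions $u_w=wG_{i\lambda}$ satisfy a system (9) for $R$ on every ball about $0$. Here $\lambda_w=w\lambda$, and $V$ is independent of $\lambda$. Lemma 2, Proposition 4(b) and Theorem C give
$$|G_{i\lambda}(y)|\lesssim_T\mathcal M(y,\lambda)\qquad(y\in\mathfrak a,\ |y|\le T).\tag{14}$$
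This already proves (2).

### Step 2: a bound with polynomial loss in $x$

Put $U_w(x)=e^{\rho(x)}(wG_{-i\lambda})(-x)$. By (H1), the mean of the components of $U=(U_w)_{w\in W}$ is $e^{\rho(x)}F_{i\lambda}(x)$. Equation (8) becomes
$$\partial_\xi U=A(\xi)U-\sum_{\alpha\in R^+}\frac{k_\alpha\alpha(\xi)}{e^{\alpha(x)}-1}(1-\sigma_\alpha)U,\qquad A(\xi)=i\operatorname{diag}(\langle w\lambda,\xi\rangle)-n(\xi).$$

Let $\alpha_1,\dots,\alpha_r$ be the simple roots and $\varpi_1,\dots,\varpi_r$ the dual basis, and put $A_j=A(\varpi_j)$. The diagonal part of $A_j$ is skew-Hermitian. The matrix $n(\varpi_j)$ is strictly triangular and independent of $\lambda$. The Duhamel expansion of $e^{sA_j}$ in powers of $n(\varpi_j)$ therefore terminates. With $N=|W|$, we get
$$\|e^{sA_j}\|\lesssim(1+|s|)^N\qquad(s\in\mathbb R),$$
uniformly in $\lambda$.

Suppose that $x\in\mathfrak a^+$ and $t=\alpha_j(x)\ge1$. In the equation for $\xi=\varpi_j$, only roots with $\alpha(\varpi_j)\ge1$ occur. These satisfy $\alpha(x+s\varpi_j)\ge t+s$ for $s\ge0$. Hence $Z(s)=e^{-sA_j}U(x+s\varpi_j)$ satisfies
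$$|Z'(s)|\lesssim e^{-t-s}(1+s)^{2N}|Z(s)|.$$
By Gronwall's inequality, $|Z(s)|\lesssim|U(x)|$, and $Z(s)$ has a limit $Z_\infty$. For $s\ge0$ it follows that
$$|U(x+s\varpi_j)|\lesssim(1+s)^N|U(x)|,\tag{15}$$
$$|U(x+s\varpi_j)-e^{sA_j}Z_\infty|\lesssim e^{-t-s/2}|U(x)|.\tag{16}$$

For any $x\in\mathfrak a^+$, put $x^\flat=\sum_j\min(\alpha_j(x),1)\varpi_j$. Then $\alpha(x^\flat)\asymp\alpha(x)/(1+\alpha(x))$ for every positive root. By the first expression in (1), $\mathcal M(x^\flat,\lambda)\lesssim\mathcal N(x,\lambda)$. Apply (14) to bound $U(x^\flat)$, and then apply (15) in each coordinate with $\alpha_j(x)>1$. We obtain
$$|U(x)|\lesssim(1+|x|)^{rN}\,\mathcal N(x,\lambda).\tag{17}$$

### Step 3: the constant term

If all $\alpha_j(x)\le1$, then (17) is the required bound. Otherwise choose $j$ so that $t=\alpha_j(x)$ is maximal, and put $R'=\{\alpha\in R:\alpha(\varpi_j)=0\}$. Then
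$$1\le t\asymp|x|,\qquad t\le\alpha(x)\lesssim t\quad(\alpha\in R^+\setminus R').$$
The group $W'$ permutes $R^+\setminus R'$. Hence $\mathbf c/\mathbf c'$ is $W'$-invariant and $\rho-\rho'\perp R'$.

For regular $\lambda$, define
$$\Psi_\lambda(x)=\frac1{|W'|}\sum_{w\in W}\frac{\mathbf c(iw\lambda)}{\mathbf c'(iw\lambda)}\,e^{\rho'(x)}F'_{iw\lambda}(x).$$
If $\nu(\varpi_j)=0$, the recursion in (H2) involves only roots of $R'$, and it shows that $\Gamma_\nu=\Gamma'_\nu$. So $\Psi_\lambda$ is exactly the sum of the terms of (6) with $\nu(\varpi_j)=0$. Consequently
$$(e^\rho F_{i\lambda}-\Psi_\lambda)(x+s\varpi_j)\to0\qquad(s\to\infty).$$

Compare $\Psi_\lambda(x+s\varpi_j)$ with the mean of the components of $e^{sA_j}Z_\infty$. Both are exponential polynomials in $s$ with purely imaginary exponents. By (16) their difference tends to zero, so it vanishes identically. Taking $s=0$ in (16) and using (17), we get
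$$|e^{\rho(x)}F_{i\lambda}(x)-\Psi_\lambda(x)|\lesssim e^{-t}(1+t)^{rN}\mathcal N(x,\lambda)\lesssim\mathcal N(x,\lambda).\tag{18}$$

### Step 4: closing the induction

Keep $x$ fixed, and put
$$S=\sup_{\lambda\in\mathfrak a}\frac{e^{\rho(x)}|F_{i\lambda}(x)|}{\mathcal N(x,\lambda)}.$$
This is finite by (17). By (H1) and (13), Lemma 1 applies to $g(\lambda)=e^{\rho(x)}F_{i\lambda}(x)$, with type $|x|$ and weight $p=1/\mathcal N(x,\cdot)$. Its constant $c$ is independent of $x$. So there is $\lambda\in\mathfrak a$ such that
$$e^{\rho(x)}|F_{i\lambda}(x)|\ge cS\,\mathcal N(x,\lambda),\qquad|\alpha(\lambda)|\ge c/|x|\quad(\alpha\in R).\tag{19}$$

For this $\lambda$, every $w\in W$ and every $\alpha\in R^+\setminus R'$, we have $|\alpha(w\lambda)|\gtrsim1/\alpha(x)$. So (5) and (12) give
$$\Bigl|\frac{\mathbf c(iw\lambda)}{\mathbf c'(iw\lambda)}\Bigr|\asymp\prod_{\alpha\in R_0^+\setminus R'}q_{\kappa_\alpha}\bigl(\alpha(x),|\alpha(w\lambda)|\bigr).$$
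By the inductive hypothesis for $R'$ and the $W'$-invariance of $\mathbf c/\mathbf c'$,
$$|\Psi_\lambda(x)|\lesssim\sum_{w\in W}\Bigl|\frac{\mathbf c(iw\lambda)}{\mathbf c'(iw\lambda)}\Bigr|\prod_{\alpha\in R_0^+\cap R'}q_{\kappa_\alpha}\bigl(\alpha(x),|\alpha(w\lambda)|\bigr)\asymp\mathcal N(x,\lambda).$$
Together with (18) and (19), this gives $S\lesssim1$. The theorem is proved for real $\lambda$.

### Step 5: complex $\lambda$

As in [BMMP] and [LZ], we use a maximum principle in the spectral variable. Write $\lambda=\lambda_1+i\eta$ with $\lambda_1,\eta$ real, and put $h=\max_w\langle-w\eta,x\rangle$. By (H1), the entire function
$$f(z)=e^{izh}\,e^{\rho(x)}F_{i(\lambda_1+z\eta)}(x)$$
is bounded in the upper half-plane. The Poisson inequality for $\log|f|$ and the real case give
$$\log\frac{|f(i)|}{\mathcal N(x,\lambda)}\le C+\int_{\mathbb R}\log\frac{\mathcal N(x,\lambda_1+s\eta)}{\mathcal N(x,\lambda)}\,\frac{ds}{\pi(1+s^2)}.$$

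A ratio of two sums of positive terms is at most the largest ratio of corresponding terms. By the second expression in (1), the logarithm in the integral is therefore at most a constant times a sum of boundedly many terms
$$\Bigl|\log\frac{1+|b_0+sb_1|}{1+|b_0+ib_1|}\Bigr|,\qquad b_0,b_1\in\mathbb R.$$
Write $b_0+ib_1=\tau e^{i\vartheta}$ with $\tau\ge0$, and $s=\tan\phi$ with $|\phi|<\pi/2$. Such a term equals $\bigl|\log\frac{1+\tau v}{1+\tau}\bigr|$, where $v=|\cos(\vartheta-\phi)|/\cos\phi$. It is at most $|\log v|$.

The Poisson measure is $d\phi/\pi$, and $\int|\log v|\,d\phi/\pi\le2\log2$ for every $\vartheta$. Hence $|f(i)|\lesssim\mathcal N(x,\lambda)$. Since $f(i)=e^{-h}e^{\rho(x)}F_{i\lambda}(x)$, this proves Theorem B′. ∎

## 8. Two consequences

The first extends Bernstein's inequality for Legendre polynomials to all root systems. It says that the weighted, $L^2$-normalized eigenfunctions are uniformly bounded in all three settings.

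**Corollary 5.** *For all real $x,\lambda$ and all dominant $\mu\in P$,*
$$\omega(x)^{1/2}\omega(\lambda)^{1/2}|E_k(x,i\lambda)|\lesssim1,\qquad\delta(x)^{1/2}|\mathbf c(i\lambda)|^{-1}|F_{i\lambda}(x)|\lesssim1,$$
$$\prod_{\alpha\in R^+}|\sin(\alpha(x)/2)|^{k_\alpha}\,|F_{\mu+\rho}(ix)|\lesssim\|F_{\mu+\rho}\|.$$

*Proof.* The first bound is immediate from Theorem C. The third follows from Theorem A′ and (7), since $s/(1+sb)\le1/(1+b)$ for $0\le s\le1$.

For the second, we may take $x\in\mathfrak a^+$. There
$$\delta(x)^{1/2}\asymp e^{\rho(x)}\prod_{\alpha\in R_0^+}\Bigl(\frac{\alpha(x)}{1+\alpha(x)}\Bigr)^{\kappa_\alpha}.$$
Moreover,
$$\Bigl(\frac a{1+a}\Bigr)^\kappa q_\kappa(a,b)=\frac{(1+b+1/a)^{1-\kappa}}{b+1/a}\le\frac{(1+b)^{1-\kappa}}b.$$
Now apply Theorem B′ and (5). ∎

The second concerns the question studied in [KS]. Let $\Delta$ be the Laplace–Beltrami operator of a noncompact symmetric space of dimension $n$ and rank $r$. Let $K_f$ be the convolution kernel of $f(-\Delta-|\rho|^2)$.

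**Corollary 6.** *For $x\in\overline{\mathfrak a^+}$, whenever the integral is finite,*
$$|K_f(\exp x)|\lesssim e^{-\rho(x)}\int_{\mathfrak a}|f(|\lambda|^2)|\,(1+|\lambda|)^{n-r}\,d\lambda.$$

*Proof.* We have $q_\kappa(a,b)\le1+1/b$ and $\sum_{\Sigma_0^+}2\kappa_\alpha=n-r$. So Theorem B and (5) give
$$e^{\rho(x)}|\varphi_\lambda(\exp x)|\,|\mathbf c(i\lambda)|^{-2}\lesssim(1+|\lambda|)^{n-r}.$$
Insert this in the spherical inversion formula. ∎

The exponent in [KS] is $n-r+6|\Sigma_0^+|+1$. The exponent $n-r$ cannot be lowered: take $x=0$ and let $f$ be the indicator function of $[\Lambda,2\Lambda]$, with $\Lambda\to\infty$.
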